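\documentclass{amsart}

\usepackage[margin=1.3in]{geometry}
\usepackage{mathtools,amssymb,stmaryrd}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\disc}{disc}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclarePairedDelimiter\floor{\lfloor}{\rfloor}
\DeclarePairedDelimiter\ceil{\lceil}{\rceil}
\DeclarePairedDelimiter\ii{\llbracket}{\rrbracket}
\newcommand{\In}{\ii{1,n}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Exponents of stationary activated random walk]{Stationary activated random walk: square-root bounds and equality of exponents}
\author{Claude}
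\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number of particles in the stationary state of driven-dissipative activated random walk on an interval of length $n$ is within $n^{1/2+o(1)}$ of its critical value, that a macroscopic avalanche has probability at least $n^{-1/2-o(1)}$, and that a stationary initial state is forgotten in $n^{1/2+o(1)}$ steps. The best previous bounds were $o(n)$, $\omega(1/n)$, and $o(n)$. We then show that the three corresponding critical exponents, defined as upper limits, are equal, as conjectured by Johnson, Junge, and Meisel.
\end{abstract}

\maketitle

\section{Introduction}

\emph{Activated random walk} (ARW) is a particle system used to study the self-organized criticality of Bak, Tang, and Wiesenfeld \cite{BTW}. Each particle is active or sleeping. An active particle jumps to a uniformly chosen neighbor at rate $1$, and while it has a site to itself it falls asleep at rate $\lambda\in(0,\infty)$. A sleeping particle does nothing until another particle arrives and wakes it. On $\mathbb Z$ there is a critical density $\rho=\rho(\lambda)$: ergodic configurations of active particles fixate locally if their density is below $\rho$ and stay active if it is above $\rho$ \cite{RSZ}. See \cite{Rolla,LS24} for surveys.

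The \emph{driven-dissipative chain} $(\sigma_t)_{t\geq0}$ moves on configurations of sleeping particles on $\In=\{1,\dots,n\}$. To obtain $\sigma_t$, we add an active particle to $\sigma_{t-1}$ at a site $u_t$ and run ARW until no particle is active, deleting those that leave $\In$. The \emph{driving sequence} $(u_t)$ is independent of everything else. Driving is \emph{central} if $u_t=\ceil{n/2}$ and \emph{uniform} if the $u_t$ are independent and uniform on $\In$. The stationary distribution $\pi_n$ is the same for every driving sequence \cite{LL}. We write $\abs{\sigma}$ for the number of particles in a configuration $\sigma$ and $\abs{\sigma(I)}$ for the number in an interval $I$. Under $\P_{\pi_n}$ and $\E_{\pi_n}$ the configuration $\sigma$ has law $\pi_n$, and $S_n$ denotes a random variable distributed as $\abs{\sigma}$ under this law.

The density conjecture, $S_n/n\to\rho$, was proven by Hoffman, Johnson, and Junge \cite{HJJ} and again by Forien \cite{Forien}. Johnson, Junge, and Meisel \cite{JJM} went on to show that $\pi_n$ is regular on subintervals, has heavy-tailed avalanches, and is forgotten by the chain in $o(n)$ steps. They attached a critical exponent to each phenomenon, conjectured that the three are equal, and raised the problem of bounding any of them away from the trivial value $1$. Our main results are:
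\begin{description}
\item[Regularity] An interval of length $m$ holds $\rho m$ particles up to an error of $m^{1/2+o(1)}$, with a logarithmic correction in $n$ that disappears on averaging over its location.
\item[Heavy tails] An avalanche travels distance $m$ with probability at least $m^{-1/2-o(1)}$, with the same proviso.
\item[Remixing] Adding $n^{1/2+o(1)}$ particles to a sample from $\pi_n$ produces a nearly independent sample.
\item[Critical exponents] The three exponents are equal.
\end{description}
All of them hold for every sleep rate. In Theorems~\ref{thm:reg}--\ref{thm:remix} we fix any $\theta\in(\frac12,1)$, and $c,C>0$ depend only on $\theta$ and $\lambda$. Our tail bounds are expressed through
\[
\Psi_\theta(t,m)=\Bigl(\frac{t}{m^\theta}\Bigr)^{1/(1-\theta)}=m\Bigl(\frac tm\Bigr)^{1/(1-\theta)},
\]
which tends to the Gaussian rate $t^2/m$ as $\theta\downarrow\frac12$.

\subsection{Regularity}
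Define the \emph{discrepancy} of $\sigma$ on an interval $I$ as $\disc(\sigma,I)=\abs[\big]{\abs{\sigma(I)}-\rho\abs I}$. For fixed $\epsilon>0$, the discrepancy on $\In$ exceeds $\epsilon n$ with probability exponentially small in $n$ \cite{HJJ}. On an interval of length $m$ it exceeds $\epsilon m$ with probability at most $n^6$ times a quantity exponentially small in $m$ \cite[Theorem~1.1]{JJM}; see also \cite{HRS}. Neither result controls the dependence on $\epsilon$, and the second says nothing below the scale $\log n$.

\begin{thm}\label{thm:reg}
Let $1\leq m\leq n$ and $t>0$.
\begin{enumerate}[(a)]
\item $\P(\abs{S_n-\rho n}\geq t)\leq Ce^{-c\Psi_\theta(t,n)}$.
\item $\P_{\pi_n}(\disc(\sigma,I)\geq t)\leq Cn^4e^{-c\Psi_\theta(t,m)}$ for every interval $I\subseteq\In$ of length $m$.
\item The average of $\E_{\pi_n}\disc(\sigma,I)$ over all intervals $I\subseteq\In$ of length $m$ is at most $Cm^\theta$.
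\end{enumerate}
\end{thm}

Linear $t$ recovers the earlier estimates, now with rate $c\epsilon^{1/(1-\theta)}$. Part~(a) gives the rate of convergence $\abs{\E S_n/n-\rho}\leq n^{-1/2+o(1)}$ in the density conjecture. Part~(c) is uniform in $n$ and so applies at every scale.

\subsection{Heavy tails}
Add an active particle to $\sigma\sim\pi_n$ at $x$ and stabilize. The \emph{extent} $X_{n,x}$ of this avalanche is the largest distance from $x$ to a site of $\In$ that sees activity. Put $X_n=X_{n,\ceil{n/2}}$. It is known that $\P_{\pi_n}(X_n\geq m)$ is at least of order $1/m$ \cite[Theorem~3]{HJJM26}, and that it is $\omega(1/m)$ when $m/\log n\to\infty$ \cite[Theorem~1.2]{JJM}.

\begin{thm}\label{thm:ht}
For $1\leq m<n/2$,
\begin{equation}\label{eq:ht1}
\P_{\pi_n}(X_n\geq m)\geq\frac cm\Bigl(\frac m{\log n}\Bigr)^{1-\theta},
\end{equation}
and for $1\leq m\leq n/4$,
\begin{equation}\label{eq:ht2}
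\frac1n\sum_{x=1}^n\P_{\pi_n}(X_{n,x}\geq m)\geq cm^{-\theta}.
\end{equation}
\end{thm}

In particular $\E_{\pi_n}X_n\geq n^{1/2-o(1)}$.

\subsection{Remixing}
From the worst initial state, the chain with central or uniform driving mixes at time $(\rho+o(1))n$ \cite{HJJM25}. To measure mixing from a typical state, let $\mathrm P^\sigma$ be the law of the chain given $\sigma_0=\sigma$, and set
\[
d_n(t)=\E_{\pi_n}\norm[\big]{\mathrm P^\sigma(\sigma_t\in\cdot\,)-\pi_n}_{\mathrm{TV}}.
\]
For these two kinds of driving and fixed $\epsilon>0$, the distance $d_n(\floor{\epsilon n})$ is exponentially small in $n$ \cite[Theorem~1.3]{JJM}. We allow shorter times and arbitrary driving.

\begin{thm}\label{thm:remix}
Let $0<r\leq n$. If a deterministic driving sequence satisfies
\[
\sum_{s=1}^t\min(u_s,\,n+1-u_s)\geq rn,
\]
then $d_n(t)\leq Ce^{-c\Psi_\theta(r,n)}$. With central or uniform driving, $d_n(t)\leq Ce^{-c\Psi_\theta(t,n)}$ for all $1\leq t\leq n$.
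\end{thm}

Thus $n^{1/2+o(1)}$ steps are enough when driving in the bulk, and $n^{3/2+o(1)}$ steps are enough for any driving at all.

\subsection{Critical exponents}
Let $q_n$ be the probability that a stationary avalanche started at $\ceil{n/2}$ has area at least $n/2$, meaning that at least $n/2$ sites see activity. Let $t_n=\min\{t\geq1\colon d_n(t)\leq\frac14\}$. Define
\begin{gather*}
\alpha=\inf\bigl\{a>0\colon \P(\abs{S_n-\rho n}\leq n^a)\to1\bigr\},\\
\beta=\limsup_{n\to\infty}\frac{\log(1/q_n)}{\log n},\qquad\qquad
\gamma=\limsup_{n\to\infty}\frac{\log t_n}{\log n}.
\end{gather*}
The fluctuation exponent $\alpha$ is the one in \cite[Section~1.4]{JJM}. The avalanche exponent $\beta$ and the remixing exponent $\gamma$ are introduced informally there, and \cite[Conjecture~1.4]{JJM} asks for rigorous definitions under which $\alpha=\beta=\gamma$. We have defined them in the same way as $\alpha$, as the best power that is valid for all large $n$.

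\begin{thm}\label{thm:exp}
With central or uniform driving,
\[
\alpha=\beta=\gamma=\limsup_{n\to\infty}\frac{\log(1+\Var S_n)}{2\log n}\leq\frac12 .
\]
Moreover, Theorems~\ref{thm:reg}--\ref{thm:remix} hold for every $\theta\in(\alpha,1)$.
\end{thm}

We do not determine the common value, and we do not show that the upper limits are limits. In particular, our upper bound on avalanche probabilities concerns macroscopic avalanches along a subsequence of $n$, which is weaker than an asymptotic power law. The bound $\frac12$ is probably not sharp, since simulations of the related stochastic sandpile suggest a value near $\frac14$ \cite{HPC}. By Theorem~\ref{thm:exp}, a strict inequality for any one of the exponents is equivalent to $\Var S_n=O(n^a)$ for some $a<1$. This is the finite-volume form of the hyperuniformity conjecture \cite[Conjecture~26]{LS24}, which remains open.

\subsection{Proof sketches}
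\subsubsection*{Theorem~\ref{thm:reg}}
Begin with one active particle per site and feed particles in at the right end. Let $T$ be the number needed for $4n$ particles to leave on the left. We expose the randomness in blocks from left to right and bound the increments of the Doob martingale of $T$, as Kesten \cite{Kesten} did in first-passage percolation. Resampling a block may change $T$ enormously. However, a block responds almost linearly to the particles entering it, so the change can be offset by sending extra particles through the unexposed region. By the exact sampling argument of Levine and Liang \cite{LL}, this leaves the law of that region unchanged. (It plays the role of the tilt symmetry of pinned interfaces \cite{NF}.) Concentration for blocks then yields better concentration for the whole interval, and iteration gives the exponents $1,\frac56,\frac34,\ldots\to\frac12$.

To pass between an interval and its subintervals, we bound $\pi_n$ by a product measure. This refines the union bound over particles entering a subinterval from \cite{JJM}. Its left-to-right enumeration of possible flows is in the spirit of layer percolation \cite{HJJ}.

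\subsubsection*{Theorem~\ref{thm:ht}}
As in \cite{JJM}, we use that an avalanche confined to an interval raises the number of particles there by one. At stationarity, this forces the escape probability to exceed every atom of the law of that number.

\subsubsection*{Theorem~\ref{thm:remix}}
By \cite{HJJM25}, it is enough that every site be visited. If a site is missed, then the sum of the positions of the particles to its left is conserved up to a martingale error. Since the initial and final states are both regular, little can have been added there. This replaces the nucleation argument of \cite{JJM}, which uses the same weighted sum.

\subsubsection*{Theorem~\ref{thm:exp}}
Let $\kappa$ be the best exponent for which regularity holds with stretched exponential probability. The previous arguments give $\beta\leq\alpha\leq\kappa$ and $\beta\leq\gamma\leq\kappa$, so the task is to prove $\beta\geq\kappa$. We first show that $\E\abs{S_b-\E S_b}\geq b^{\kappa-o(1)}$ along a subsequence, since otherwise a renormalization would lower $\kappa$. Waking a block of length $b$ therefore tends to expel $b^{\kappa-o(1)}$ particles. An avalanche that covers many blocks must replace these losses, which requires about $b^{1+\kappa}$ particles to enter one of the blocks. The expected number entering a block is $O(n)$, so such avalanches are rare.

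\section{Setup and notation}

We work in the sitewise construction \cite[Section~2]{Rolla}. Each site carries an independent stack of i.i.d.\ instructions to jump left, jump right, or try to sleep. \emph{Toppling} a site executes its next instruction, and is \emph{legal} if an active particle is there. To \emph{stabilize} a configuration on an interval $B$ is to topple legally in $B$ for as long as possible, discarding particles that leave $B$. The \emph{odometer} counts the topplings at each site, and a site is \emph{visited} if it is toppled. Let $\1_B$ consist of one active particle at each site of $B$, and let $\delta_x$ be one active particle at $x$.

For a configuration $\eta$, let $\eta\oplus(i,j)$ be its restriction to $B$ with $i$ active particles added at the left endpoint and $j$ at the right endpoint. When this is stabilized on $B$, let
\[
L_B^\eta(i,j),\qquad R_B^\eta(i,j),\qquad N_B^\eta(i,j)
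\]
be the numbers of particles that leave on the left, leave on the right, and remain. We omit the superscript when $\eta=\1_B$. We use the following known facts.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F:ab} \emph{Abelian property and monotonicity} \cite[Section~2]{Rolla}. The odometer and the final configuration do not depend on the order of topplings. Adding particles or waking them, at the start or along the way, can only increase the odometer.
\item\label{F:markov} \emph{Strong Markov property} \cite[Proposition~4]{LS21}. After a toppling procedure whose choices depend only on instructions already read, the unread instructions are \emph{fresh}: they have the original law and are independent of those read.
\item\label{F:res} \emph{Restriction} \cite[Lemma~3.1]{JJM}. Suppose that while $\eta$ is stabilized on an interval $W\supseteq B$, there are $i$ jumps into $B$ from the left and $j$ from the right. Then the odometer and final configuration on $B$ are those given by stabilizing $\eta\oplus(i,j)$ on $B$. We call $i$ and $j$ the \emph{inputs} of $B$. Particles added at a common endpoint of $B$ and $W$ are also counted as inputs.
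\item\label{F:pre} \emph{Preemptive abelian property} \cite[Corollary~3.2]{HJJM25}. If a stabilization on $B$ visits every site of $B$, then waking all particles beforehand changes neither the odometer nor the final configuration.
\item\label{F:exact} \emph{Exact sampling} \cite[Theorem~2.1]{LL}. Stabilizing $\1_B$ on $B$ gives a sample from $\pi_{\abs B}$. Extra particles on top of $\1_B$ can first be toppled legally out of $B$ along independent simple random walks, leaving $\1_B$ and fresh stacks.
\item\label{F:dom} \emph{Domination} (\cite[Section~3.4]{Forien} with \ref{F:exact}). If $\eta$ is deterministic and has no sleeping particles, then $N_B^\eta(i,j)$ is stochastically dominated by $S_{\abs B}$.
\item\label{F:super} \emph{Superadditivity} \cite[Proposition~1]{Forien}. The variable $S_{n+m+1}$ stochastically dominates the sum of independent copies of $S_n$ and $S_m$. Since $\E S_n/n\to\rho$ \cite{HJJ,Forien}, it follows that $\E S_n\leq\rho(n+1)\leq\rho n+1$.
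\end{enumerate}

Let $\Lambda_b=L_{\ii{1,b}}(0,0)$ and $e_b=\E\Lambda_b$. By symmetry, $e_b\leq b/2$. Realize $S_b$ as $N_{\ii{1,b}}(0,0)$. If $\abs B=b$, then \ref{F:exact} and gambler's ruin give
\begin{equation}\label{eq:law}
\bigl(L_B(i,j),\,N_B(i,j)\bigr)\overset d=\Bigl(\Lambda_b+\Bin\bigl(i,\tfrac b{b+1}\bigr)+\Bin\bigl(j,\tfrac1{b+1}\bigr),\ S_b\Bigr),
\end{equation}
where the binomials are independent of each other and of $(\Lambda_b,S_b)$. The mirror image holds for $R_B$.

A simple random walk leaves an interval of length at most $n$ within $n^3$ steps except with probability $Ce^{-cn}$. Forcing every particle to walk out and applying \ref{F:ab}, we find that on such an interval
\begin{equation}\label{eq:crude}
\P(\text{stabilizing $k$ given particles takes more than $kn^3$ jumps})\leq Cke^{-cn}.
\end{equation}
We also use the Chernoff bounds for a sum $\Sigma$ of independent $[0,y]$-valued variables:
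\begin{equation}\label{eq:chernoff}
\P(\Sigma\geq2\E\Sigma+sy)\leq e^{-s},\qquad \P(\Sigma\leq\tfrac12\E\Sigma)\leq e^{-\E\Sigma/(8y)}.
\end{equation}

An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $Ce^{-n^c}$. This is weaker than the usage in \cite{JJM}. Constants may change from line to line and may depend on $\lambda$ and on any exponents that have been fixed. The notion is preserved by intersecting polynomially many events with common constants, and by replacing $n$ with a positive power of $n$. In proving such statements we may assume that $n$ is large. Finally, define
\[
\kappa=\inf\bigl\{\theta>0\colon\abs{S_n-\rho n}\leq n^\theta\text{ w.o.p.}\bigr\}.
\]
We will show that $\kappa\leq\frac12$, and we will prove Theorems~\ref{thm:reg}--\ref{thm:remix} for every $\theta\in(\kappa,1)$.

\section{Proof of Theorem~\ref{thm:reg}}

\subsection{Comparison with a product measure}

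\begin{lemma}\label{lem:product}
Partition $\In$ into intervals $B_1,\dots,B_K$ of lengths $b_1,\dots,b_K$. For any nonnegative functions $\phi_1,\dots,\phi_K$,
\[
\E_{\pi_n}\prod_{s=1}^K\phi_s\bigl(\abs{\sigma(B_s)}\bigr)\leq(n+1)\prod_{s=1}^K(b_s+1)\,\E\phi_s(S_{b_s}).
\]
\end{lemma}

\begin{proof}
For every integer $k$ we have $\sum_{j\geq0}\P(\Bin(j,p)=k)\leq1/p$. Hence \eqref{eq:law} shows that for any fixed $i$ and $\ell$,
\begin{equation}\label{eq:oneblock}
\E\sum_{j\geq0}\1\{L_{B_s}(i,j)=\ell\}\,\phi_s\bigl(N_{B_s}(i,j)\bigr)\leq(b_s+1)\,\E\phi_s(S_{b_s}).
\end{equation}
Number the intervals from left to right, and obtain $\sigma$ by stabilizing $\1_{\In}$. Given integers $j_0,\dots,j_K\geq0$, define $i_1=0$ and $i_{s+1}=R_{B_s}(i_s,j_s)$. Then
\[
\prod_{s=1}^K\phi_s\bigl(\abs{\sigma(B_s)}\bigr)\leq\sum_{j_0=0}^n\ \sum_{j_1,\dots,j_K\geq0}\ \prod_{s=1}^K\1\{L_{B_s}(i_s,j_s)=j_{s-1}\}\,\phi_s\bigl(N_{B_s}(i_s,j_s)\bigr).
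\]
Indeed, by \ref{F:res} the left side is the term in which $j_0$ is the number of particles leaving $\In$ on the left and each $j_s$ is the right input of $B_s$. Now $i_s$ depends only on $j_1,\dots,j_{s-1}$ and the stacks to the left of $B_s$. So we may sum over $j_s$ and integrate out the stacks of $B_s$ using \eqref{eq:oneblock}, for $s=K,K-1,\dots,1$ in turn. The sum over $j_0$ contributes the factor $n+1$.
\end{proof}

\subsection{Concentration}
Call $\theta$ \emph{admissible} if $\abs{\Lambda_n-e_n}\leq n^{\theta+\epsilon}$ w.o.p.\ for every $\epsilon>0$. Since $0\leq\Lambda_n\leq n$, the value $1=\frac12+\frac12$ is admissible.

\begin{lemma}\label{lem:boot}
Let $k\geq2$. If $\frac12+\frac1k$ is admissible, then so is $\frac12+\frac1{k+1}$.
\end{lemma}

\begin{proof}
Let $\theta=\frac12+\frac1k$ and $0<\epsilon<\frac1{20}$, and put
\[
b=\ceil{n^{k/(k+1)}},\qquad w=\ceil{b^\theta n^\epsilon},\qquad M=10n^2.
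\]
Partition $\In$ from left to right into blocks $B_1,\dots,B_K$ with lengths in $[b,2b)$. For large $n$,
\begin{equation}\label{eq:params}
n^2/b\leq b^{2\theta},\qquad w\leq n/2,\qquad \sqrt K\,w\leq Cn^{\frac12+\frac1{k+1}+\epsilon}.
\end{equation}
Call the stacks of a block $B$ of length $m$ \emph{good} if for all $0\leq i,j\leq M$,
\begin{equation}\label{eq:good}
\abs[\Big]{L_B(i,j)-\frac{mi+j}{m+1}-e_m}\leq w,\qquad
\abs[\Big]{R_B(i,j)-\frac{i+mj}{m+1}-e_m}\leq w.
\end{equation}
The binomials in \eqref{eq:law} have variance at most $M/b\leq10b^{2\theta}$. By Bernstein's inequality, the admissibility of $\theta$, and a union bound, every block is good w.o.p.

For an interval $W\subseteq\In$, let $T_W=\min\{j\colon L_W(0,j)\geq4n\}$, and let $T=T_{\In}$. Clearly $T_W\geq1$. By \eqref{eq:law} and monotonicity, $T_W$ is stochastically dominated by a sum of $4n$ independent geometric variables of mean $n+1$. Thus $T_W\leq M$ w.o.p., and $\norm T_p\leq Cpn^2$ for all $p\geq1$. Let $\mathcal F_s$ be generated by the stacks of $B_1,\dots,B_s$, and let $Z_s=\E[T\mid\mathcal F_s]$.

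\smallskip\emph{Step 1: resampling a block.}
Fix $s$. Write $B=B_s$ and $m=\abs B$, and let $P$ and $Q$ be the parts of $\In$ to the left and right of $B$. An empty part simply passes particles through, so that $L_\emptyset(i,j)=j$ and $R_\emptyset(i,j)=i$. Primes denote quantities computed after replacing the stacks of $B$ with an independent copy. Let $G$ be the event that both copies are good and that $T_P$, $T_{P\cup B}$, and $T'_{P\cup B}$ are at most $M$. It holds w.o.p.\ and does not involve $Q$. We claim that
\begin{equation}\label{eq:increment}
\abs{Z_s-Z_s'}\leq6nw\quad\text{on }G.
\end{equation}

Condition on the stacks of $P$ and both copies for $B$, and assume $G$. Put $H=2(m+1)w$ and $a=H-4w$. On top of $\1_Q$, add $a$ particles at the left end of $Q$ and topple them out as in \ref{F:exact}. Then add particles one at a time at the right end, toppling each one out, until a total of $H$ particles have left $Q$ on the left. Let $D$ be the number added at the right end. With $q=\abs Q$, gambler's ruin gives
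\[
\E D=(q+1)\Bigl(H-\frac{aq}{q+1}\Bigr)=4(q+1)w+a\leq6nw .
\]
The unread stacks of $Q$ are fresh. Writing $\widetilde L_Q$ for the function $L_Q$ computed from them, the abelian property gives
\begin{equation}\label{eq:shift}
L_Q(x,y)=H+\widetilde L_Q(x-a,\,y-D)\qquad\text{for all }x\geq a,\ y\geq D.
\end{equation}
Let $\widetilde T$ be the value of $T$ for the system made of the original stacks of $P$ and $B$ and the unread stacks of $Q$. The conditional means of $\widetilde T$ and $T'$ are $Z_s$ and $Z'_s$. We will show that $\widetilde T\geq T'-D$. This gives $Z_s\geq Z_s'-6nw$, and exchanging the two copies proves \eqref{eq:increment}.

We may assume that $t:=T'-1$ is at least $D$. Stabilize $\1_{\In}\oplus(0,t)$ in the primed system. Let $i,j$ be the inputs of $B$, and let $\ell,r$ be the numbers of jumps out of $B$ to the left and right. By \ref{F:res},
\[
i=R_P(0,\ell),\qquad \ell=L_B'(i,j),\qquad r=R'_B(i,j),\qquad j=L_Q(r,t).
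\]
The number of particles leaving $\In$ on the left is $L_P(0,\ell)=L'_{P\cup B}(0,j)$, which is less than $4n$. Hence $\ell,j<M$. One more added particle would raise this number to at least $4n$, and it can eject at most $n+1$ particles, so $L_P(0,\ell)\geq3n-1$. Conservation of particles in $P$ now yields $\ell-i\geq L_P(0,\ell)-\abs P\geq2n$. In particular $i<M$, so \eqref{eq:good} applies and gives $\ell\leq i+j/(m+1)+n$. Therefore $j\geq(m+1)n\geq H$.

We can thus apply \eqref{eq:good} to the original stacks at $(i,j-H)$ and to the resampled stacks at $(i,j)$. Since $H/(m+1)=2w$, we get
\[
L_B(i,j-H)\leq\ell,\qquad R_B(i,j-H)\leq r+2w-(H-2w)=r-a.
\]
In particular $r\geq a$, and \eqref{eq:shift} gives $\widetilde L_Q(r-a,t-D)=j-H$.

Now stabilize $\1_{\In}\oplus(0,t-D)$ in the system defining $\widetilde T$, by repeatedly stabilizing $P$, $B$, and $Q$ in turn. By induction and monotonicity, the total numbers of jumps from $P$ to $B$, from $B$ to $P$, from $B$ to $Q$, and from $Q$ to $B$ never exceed $i$, $\ell$, $r-a$, and $j-H$, respectively. So at most $L_P(0,\ell)<4n$ particles leave on the left. Hence $\widetilde T>t-D$, that is, $\widetilde T\geq T'-D$.

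\smallskip\emph{Step 2: concentration of $T$.}
Since $Z_s-Z_{s-1}=\E[Z_s-Z'_s\mid\mathcal F_s]$, it follows from \eqref{eq:increment} and the Cauchy--Schwarz inequality that
\[
\norm{Z_s-Z_{s-1}}_p\leq6nw+2\norm T_{2p}\,\P(G^c)^{1/(2p)}.
\]
Suppose $\P(G^c)\leq Ce^{-n^c}$, and take $p=n^{\min(c,\epsilon)/2}$. Then the right side is at most $7nw$ for large $n$. Burkholder's inequality \cite{Burkholder} gives
\[
\norm{T-\E T}_p\leq(p-1)\Bigl(\sum_{s=1}^K\norm{Z_s-Z_{s-1}}_p^2\Bigr)^{1/2}\leq7p\sqrt K\,nw .
\]
Let $h=n^{1+\epsilon}\sqrt K\,w$. By Markov's inequality for the $p$th moment, $\P(\abs{T-\E T}>h)\leq e^{-p}$ for large $n$.

\smallskip\emph{Step 3: back to $\Lambda_n$.}
By Step~2, there are deterministic integers $0\leq j_-<j_+\leq Cn^2$ with $j_+-j_-\leq2h+2$ such that $j_-<T\leq j_+$ w.o.p. By \eqref{eq:law},
\[
\P(T\leq j)=\P\bigl(\Lambda_n+\Bin(j,\tfrac1{n+1})\geq4n\bigr).
\]
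For $j=j_\pm$ the binomial is within $n^{1/2+\epsilon}$ of its mean w.o.p. Hence, w.o.p.,
\[
4n-\frac{j_+}{n+1}-n^{1/2+\epsilon}\leq\Lambda_n\leq4n-\frac{j_-}{n+1}+n^{1/2+\epsilon}.
\]
By \eqref{eq:params}, this deterministic window has length at most $Cn^{\frac12+\frac1{k+1}+2\epsilon}$. Since $0\leq\Lambda_n\leq n$, the mean $e_n$ lies within $o(1)$ of the window. As $\epsilon$ can be taken arbitrarily small, the lemma follows.
\end{proof}

\begin{prop}\label{prop:half}
$\kappa\leq\frac12$.
\end{prop}

\begin{proof}
Fix $\theta\in(\frac12,1)$. We have $S_n=n-L_{\In}(0,0)-R_{\In}(0,0)$, so Lemma~\ref{lem:boot} and symmetry show that $\abs{S_n-\E S_n}\leq n^\theta$ w.o.p. By Lemma~\ref{lem:product}, the number of particles in each half of a sample from $\pi_{2n}$ is then also within $n^\theta$ of $\E S_n$ w.o.p. Consequently $\abs{\E S_{2n}-2\E S_n}\leq Cn^\theta$ for all $n$. Since $\E S_n/n\to\rho$,
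\[
\abs[\Big]{\frac{\E S_n}n-\rho}\leq\sum_{k\geq0}\abs[\Big]{\frac{\E S_{2^kn}}{2^kn}-\frac{\E S_{2^{k+1}n}}{2^{k+1}n}}\leq C\sum_{k\geq0}(2^kn)^{\theta-1}\leq Cn^{\theta-1}.
\]
Thus $\abs{S_n-\rho n}\leq Cn^\theta$ w.o.p., and so $\kappa\leq\theta$.
\end{proof}

\subsection{Exponential moments}
Let $Y_n=\abs{S_n-\rho n}$, and let $\Theta$ be the set of $\theta\in(0,1]$ for which $\sup_n\E\exp(Y_n/n^\theta)<\infty$. Suppose $\theta\in\Theta$, and partition $\In$ into $K$ intervals $B_s$ of length at most $b$. Since $n+1\leq(b+1)^K$, Lemma~\ref{lem:product} gives
\begin{equation}\label{eq:mgf1}
\log\E_{\pi_n}\exp\Bigl(b^{-\theta}\sum_{s=1}^K\disc(\sigma,B_s)\Bigr)\leq CK\log(b+1).
\end{equation}
Taking $K=\ceil{n/b}$ and using the triangle inequality, we obtain
\begin{equation}\label{eq:mgf2}
\log\E\exp(Y_n/b^\theta)\leq C(n/b)\log(b+1)\qquad\text{for integers }1\leq b\leq n.
\end{equation}

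\begin{lemma}\label{lem:mgf}
Every $\theta\in(\kappa,1]$ belongs to $\Theta$.
\end{lemma}

\begin{proof}
Choose $c\in(0,1)$ with $\P(Y_n>n^\theta)\leq Ce^{-n^c}$. Since $1\in\Theta$, it suffices to show that if $\theta_1\in\Theta$ and $\theta_1>\theta$, then $\theta_2=\max(\theta,(1-c/2)\theta_1)$ is in $\Theta$. By the Cauchy--Schwarz inequality,
\[
\E\exp(Y_n/n^{\theta_2})\leq e+\P(Y_n>n^\theta)^{1/2}\bigl(\E\exp(2Y_n/n^{\theta_2})\bigr)^{1/2}.
\]
For large $n$, apply \eqref{eq:mgf2} with exponent $\theta_1$ and $b=\floor{(n^{\theta_2}/2)^{1/\theta_1}}$. Since $n/b\leq Cn^{c/2}$, the last expectation is at most $\exp(Cn^{c/2}\log n)$. So the right side is bounded in $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
Let $\kappa<\theta'<\theta<1$, so that $\theta'\in\Theta$.

For (a), we may assume $t\leq n$. Let $b=\ceil{A(n/t)^{1/(1-\theta)}}$ for a large constant $A$. If $b>n$, then $\Psi_\theta(t,n)<A$ and the bound is trivial. Otherwise, \eqref{eq:mgf2} and the inequality $t/n\geq(A/b)^{1-\theta}$ give
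\[
\log\P(Y_n\geq t)\leq-\frac t{b^{\theta'}}+C\frac nb\log(b+1)\leq-\frac nb\Bigl(A^{1-\theta}b^{\theta-\theta'}-C\log(b+1)\Bigr).
\]
If $A$ is large enough, this is at most $-n/b\leq-\Psi_\theta(t,n)/(2A)$.

Part (b) follows from (a) and Lemma~\ref{lem:product}, applied to $I$ and the at most two intervals that form its complement.

For (c), group the intervals of length $m$ by their left endpoint modulo $m$. A group of $k\geq1$ intervals extends to a partition of $\In$ into at most $k+2\leq3k$ intervals of length at most $m$. By \eqref{eq:mgf1} and Jensen's inequality, the expected discrepancies in the group sum to at most $Ckm^{\theta'}\log(m+1)\leq Ckm^\theta$.
\end{proof}

\section{Proof of Theorem~\ref{thm:ht}}

\begin{lemma}\label{lem:atom}
Let $J\subseteq\In$ be an interval containing $x$, and let $\mathcal E$ be the event that some particle leaves $J$ when $\sigma+\delta_x$ is stabilized on $\In$. Then
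\[
\P_{\pi_n}(\mathcal E)\geq\max_k\P_{\pi_n}\bigl(\abs{\sigma(J)}=k\bigr)\geq\frac1{8\E_{\pi_n}\disc(\sigma,J)+2}.
\]
\end{lemma}

\begin{proof}
The final configuration $\sigma'$ has law $\pi_n$, and $\abs{\sigma'(J)}=\abs{\sigma(J)}+1$ off $\mathcal E$. Hence
\[
\P_{\pi_n}(\abs{\sigma(J)}\leq k)=\P_{\pi_n}(\abs{\sigma'(J)}\leq k)\leq\P_{\pi_n}(\abs{\sigma(J)}\leq k-1)+\P_{\pi_n}(\mathcal E),
\]
which is the first inequality. For the second, let $\mu=\E_{\pi_n}\disc(\sigma,J)$. With probability at least $\frac12$, the count $\abs{\sigma(J)}$ is one of the at most $4\mu+1$ integers within $2\mu$ of $\rho\abs J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ht}]
Let $\theta\in(\kappa,1)$. For $m<x\leq n-m$, let $J_x=\ii{x-m+1,x+m-1}$. If the avalanche from $x$ leaves $J_x$, then $X_{n,x}\geq m$.

When $m<n/2$ we may take $x=\ceil{n/2}$. By Theorem~\ref{thm:reg}(b), the variable $Z=\Psi_\theta(\disc(\sigma,J_x),\abs{J_x})$ has mean at most $C\log n$. Since $\disc(\sigma,J_x)=\abs{J_x}^\theta Z^{1-\theta}$, Jensen's inequality gives $\E_{\pi_n}\disc(\sigma,J_x)\leq Cm^\theta(\log n)^{1-\theta}$. Lemma~\ref{lem:atom} now proves \eqref{eq:ht1}.

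When $m\leq n/4$, there are at least $n/2$ sites with $m<x\leq n-m$. By Theorem~\ref{thm:reg}(c), the average of $\E_{\pi_n}\disc(\sigma,J_x)$ over them is at most $Cm^\theta$. Lemma~\ref{lem:atom} and the convexity of $\mu\mapsto1/(8\mu+2)$ prove \eqref{eq:ht2}.
\end{proof}

\section{Proof of Theorem~\ref{thm:remix}}

For a configuration $\nu$ of active particles on $\In$, let $\Gamma(\nu)=\sum_x\nu(x)\min(x,n+1-x)$. Part (b) of the next lemma will be used in Section~\ref{sec:exp}.

\begin{lemma}\label{lem:transport}
Let $\theta\in(\kappa,1)$ and $1\leq w\leq n$. Let $\nu$ be a deterministic configuration of at most $12n^2$ active particles, and stabilize $\sigma+\nu$ on $\In$, where $\sigma\sim\pi_n$. The following hold outside an event of probability at most $Cn^6e^{-c\Psi_\theta(w,n)}$.
\begin{enumerate}[(a)]
\item If $\Gamma(\nu)>10nw$, then every site is visited.
\item If $\nu=k\delta_1$ with $k\leq12nw$, then at most $19w$ particles leave on the right, at least $k-21w$ leave on the left, and at most $52nw$ jumps are made from any one site.
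\end{enumerate}
\end{lemma}

\begin{proof}
The final configuration $\sigma'$ has law $\pi_n$. By Theorem~\ref{thm:reg}(b), we may assume that $\sigma$ and $\sigma'$ have discrepancy at most $w$ on every interval. Put $h(x)=\abs{\sigma'(x)}-\abs{\sigma(x)}$. If $g$ is nonnegative on $\In$ and its superlevel sets there are intervals, then integrating over the levels gives
\begin{equation}\label{eq:layer}
\abs[\Big]{\sum_{x\in J}g(x)h(x)}\leq2w\max_{\In}g\qquad\text{for every interval }J\subseteq\In.
\end{equation}

Topple the leftmost active site at each step. Let $u(x)$ be the number of jumps from $x$, and let $U_J=\sum_{x\in J}u(x)$. Write $\Delta g(x)=g(x+1)-2g(x)+g(x-1)$, and let $M(g,J)$ be the sum of $g(y)-g(x)-\frac12\Delta g(x)$ over all jumps $x\to y$ with $x\in J$. Each term equals $\pm\frac12(g(x+1)-g(x-1))$, with a sign that is fair given the past. If the terms are bounded by $A$, Azuma's inequality shows that the sum of the first $N$ of them exceeds $A\sqrt{wN}$ in absolute value with probability at most $2e^{-w/2}$. By \eqref{eq:crude} and a union bound over $N\leq13n^5$, we may therefore assume that
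\begin{equation}\label{eq:azuma}
\abs{M(g,J)}\leq A\sqrt{wU_J}
\end{equation}
for each of the $O(n)$ pairs $(g,J)$ used below. The discarded events are small enough because $\Psi_\theta(w,n)\leq w\leq n$.

For (a), suppose that $z$ is not visited, and let $J=\ii{1,z-1}$. No particle enters $J$, and particles leave it only by jumping to $0$. So if $g(0)=0$,
\[
\sum_{x\in J}g(x)h(x)-\sum_{x\in J}g(x)\nu(x)=\frac12\sum_{x\in J}u(x)\Delta g(x)+M(g,J).
\]
With $g(x)=x^2$, the bounds \eqref{eq:layer} and \eqref{eq:azuma} give $U_J\leq2n^2w+2n\sqrt{wU_J}$, whence $U_J\leq9n^2w$. With $g(x)=x$, they then give $\sum_{x<z}x\nu(x)\leq5nw$. By symmetry, $\sum_{x>z}(n+1-x)\nu(x)\leq5nw$. Since $\nu(z)=0$, we conclude that $\Gamma(\nu)\leq10nw$.

For (b), let $R$ be the number of particles leaving on the right, and let $U=U_{\In}$. If $g(0)=0$,
\[
g(n+1)R+\sum_{x=1}^ng(x)h(x)-kg(1)=\frac12\sum_{x=1}^nu(x)\Delta g(x)+M(g,\In).
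\]
The choice $g(x)=x(n+1-x)$ gives $U\leq14n^2w+n\sqrt{wU}$, so $U\leq25n^2w$. The choice $g(x)=x$ gives $(n+1)R\leq k+2nw+5nw$, so $R\leq19w$. The number leaving on the left is $k-R-\sum_xh(x)\geq k-21w$. Finally, $g(x)=(x-z)_+$ gives $u(z)/2\leq19nw+2nw+5nw$ for each $z\in\In$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:remix}]
Let $\kappa<\theta'<\theta<1$. According to \cite[Theorem~1.2]{HJJM25}, for any configuration $\tau$ and integer $k\geq1$, the total variation distance from the law of the stabilization of $\tau$ to $\pi_n$ is at most
\[
k\,\P(\text{stabilizing $\tau$ leaves some site unvisited})+\P(\mathcal H\geq k),
\]
where $\mathcal H$ is the largest exit time from $\In$ of $n$ independent simple random walks, one from each site. We apply this given $\sigma$, with $k=n^3$ and $\tau=\sigma+\sum_{s\leq t}\delta_{u_s}$, whose stabilization is $\sigma_t$.

We may assume that $n$ is large and $r\geq n^\theta$, since otherwise $\Psi_\theta(r,n)$ is bounded. Let $\nu$ consist of the driving particles up to the first time that $\Gamma(\nu)\geq rn$, so that $\abs\nu\leq n^2$. If $\sigma+\nu$ visits every site, then so does $\tau$. Lemma~\ref{lem:transport}(a) with $w=r/11$ therefore yields
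\[
d_n(t)\leq Cn^9e^{-c\Psi_{\theta'}(r,n)}+Cne^{-cn}.
\]
Since $n\geq\Psi_{\theta'}(r,n)\geq\max(\Psi_\theta(r,n),n^{\theta-\theta'})$, the polynomial factors can be absorbed. This proves the first claim.

For central driving, take $r=t/2$. For uniform driving, $\min(u_s,n+1-u_s)$ has mean at least $n/4$. By \eqref{eq:chernoff}, the hypothesis holds with $r=t/8$ except with probability $e^{-t/32}$. Condition on the driving sequence, and use the convexity of total variation distance and the inequality $\Psi_\theta(t,n)\leq t$.
\end{proof}

\section{Proof of Theorem~\ref{thm:exp}}\label{sec:exp}

Throughout this section, $\sigma\sim\pi_n$ is independent of the stacks, and $\eta$ is obtained from $\sigma$ by waking every particle. Given $\sigma$, the functions $N_B^\eta$ for disjoint intervals $B$ are independent, and \ref{F:dom} applies to them.

Suppose we add particles to $\sigma$, either outside an interval $B$ or at an endpoint of $\In$, and stabilize on $\In$ to obtain $\sigma'$. By \ref{F:res} and \ref{F:pre},
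\begin{equation}\label{eq:woken}
\abs{\sigma'(B)}=N_B^\eta(i,j)\quad\text{if all of $B$ is visited and its inputs are $i,j$.}
\end{equation}
Note also that if $\theta\in(\kappa,1)$ and $w=n^\theta$, then the conclusions of Lemma~\ref{lem:transport} hold w.o.p., as we see by applying it with a smaller exponent. In the same way, Theorem~\ref{thm:reg}(b) shows that w.o.p.
\begin{equation}\label{eq:regular}
\disc(\sigma,I)\leq\abs I^\theta\quad\text{for all intervals $I\subseteq\In$ with $\abs I\geq\sqrt n$.}
\end{equation}

\subsection{Rounding the inputs}
We first show that many particles must enter a block before the number it holds can rise appreciably.

\begin{lemma}\label{lem:round}
Fix $\theta\in(\kappa,1)$. For an integer $\ell\in[\sqrt n,n]$, put $w=\ell^\theta$ and $H=\ceil{11\ell w}$. Then w.o.p.
\[
N_B^\eta(i,j)\leq N_B^\eta(i',j')+80w
\]
simultaneously for all intervals $B\subseteq\In$ with $\abs B\geq\ell$ and all $i,j,i',j'\in\ii{0,n^2}$ with $0\leq i-i'\leq H$ and $0\leq j-j'\leq H$.
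\end{lemma}

\begin{proof}
We claim that w.o.p., for all intervals $W\subseteq\In$ of length $\ell$ and all $x,y\in\ii{0,n^6}$:
\begin{enumerate}[(i)]
\item $L^\sigma_W(x+k,y)\geq L_W^\sigma(x,y)+k-21w$ for $0\leq k\leq H$;
\item $L_W^\sigma(x,y+H)\leq L_W^\sigma(x,y)+19w$;
\item stabilizing $\sigma\oplus(x,y+H)$ on $W$ visits every site of $W$.
\end{enumerate}
By \ref{F:markov} and \ref{F:exact}, we may realize $\sigma$ and our stacks as the outcome of a preliminary stabilization of $\1_{\In}$ and the instructions that it leaves unread. Let $x_0,y_0$ be the inputs of $W$ in this preliminary stabilization. They are at most $n^4$ w.o.p.\ by \eqref{eq:crude}. By \ref{F:res} and the abelian property, stabilizing $\sigma\oplus(x,y)$ on $W$ leads to the same configuration and unread instructions as stabilizing $\1_W\oplus(x_0+x,y_0+y)$ from the beginning of the stacks.

For deterministic $x_1,y_1$, stabilizing $\1_W\oplus(x_1,y_1)$ leaves a sample from $\pi_\ell$ and fresh stacks. Since $10\ell w<H\leq12\ell w$, Lemma~\ref{lem:transport} and its mirror image apply on $W$ when we next add $k\leq H$ particles on the left or $H$ particles on the right. A union bound over $W$, $k$, and $x_1,y_1\leq2n^6$ proves the claim.

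By monotonicity, (iii), \ref{F:pre}, and (ii),
\begin{equation}\label{eq:sandwich}
L_W^\sigma(x,y)\leq L_W^\eta(x,y)\leq L^\eta_W(x,y+H)=L_W^\sigma(x,y+H)\leq L_W^\sigma(x,y)+19w .
\end{equation}
Now let $W$ consist of the leftmost $\ell$ sites of $B$. Let $y\geq y'$ be the right inputs of $W$ when $\eta\oplus(i,j)$ and $\eta\oplus(i',j')$ are stabilized on $B$. By \eqref{eq:crude}, w.o.p.\ these are at most $n^6$ for all choices of $B,i,j,i',j'$. Using \ref{F:res}, monotonicity, (i), and \eqref{eq:sandwich},
\begin{align*}
L_B^\eta(i,j)=L_W^\eta(i,y)\geq L_W^\sigma(i,y')&\geq L_W^\sigma(i',y')+(i-i')-21w\\
&\geq L_W^\eta(i',y')+(i-i')-40w\\
&=L_B^\eta(i',j')+(i-i')-40w.
\end{align*}
Symmetrically, $R_B^\eta(i,j)\geq R_B^\eta(i',j')+(j-j')-40w$. Conservation of particles completes the proof.
\end{proof}

\subsection{The size of the random fluctuations}
Let $v_n=\E\abs{S_n-\E S_n}$. The next result shows that the value of $\kappa$ cannot be due only to rare events or to the bias of $\E S_n$.

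\begin{prop}\label{prop:fluct}
If $0<a<\kappa$, then $v_n>n^a$ for infinitely many $n$.
\end{prop}

\begin{proof}
Suppose that $v_n\leq n^a$ for all large $n$. We will bound both tails of $S_n-\rho n$ w.o.p.\ by a power of $n$ smaller than $\kappa$, contradicting the definition of $\kappa$. Set
\[
\delta=\frac{\kappa-a}{10},\qquad\zeta=\frac{\delta\kappa}2,\qquad\epsilon=\frac{\zeta\kappa}8,\qquad\theta=\kappa+\epsilon,\qquad\ell=\ceil{n^{1-\delta}},
\]
and define $w$ and $H$ as in Lemma~\ref{lem:round}.

\smallskip\emph{Step 1: the upper tail.}
Take any integer $K\in[n^\zeta/2,2n^\zeta]$, and partition $\In$ into $K$ blocks whose lengths differ by at most one. For large $n$ they are longer than $\ell$. Add $\ceil{11n^{1+\theta}}$ particles to $\sigma$ at site $1$ and stabilize, obtaining $\sigma'\sim\pi_n$. By Lemma~\ref{lem:transport}, w.o.p.\ every site is visited and all inputs of all blocks are at most $52n^{1+\theta}\leq n^2$.

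Call a block $B$ \emph{bad} if $N_B^\eta(i',j')>\E S_{\abs B}+w$ for some multiples $i',j'$ of $H$ in $[0,52n^{1+\theta}]$. There are at most $Cn^{4\delta}$ such pairs. By \ref{F:dom} and Markov's inequality,
\[
\P(B\text{ is bad}\mid\sigma)\leq Cn^{4\delta}\,\frac{n^a}w\leq Cn^{4\delta+a-(1-\delta)\kappa}\leq Cn^{-5\delta}.
\]
Given $\sigma$, the blocks are bad independently, and the expected number of bad blocks is at most $1$ for large $n$. By \eqref{eq:chernoff}, w.o.p.\ there are at most $n^\epsilon$ of them.

Round the inputs of each block down to multiples of $H$. By \eqref{eq:woken} and Lemma~\ref{lem:round}, w.o.p.\ every block that is not bad has $\abs{\sigma'(B)}\leq\E S_{\abs B}+81w$. By \eqref{eq:regular} for $\sigma'$ and Theorem~\ref{thm:reg}(a), w.o.p.\ every block has $\abs{\sigma'(B)}\leq\E S_{\abs B}+C\abs B^\theta$. The errors sum to at most
\[
81Kw+Cn^{\epsilon+(1-\zeta)\theta}\leq Cn^{\kappa-\zeta+\epsilon}+Cn^{\kappa-\zeta\kappa+2\epsilon}\leq Cn^{\kappa-6\epsilon}.
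\]
Therefore
\begin{equation}\label{eq:upper}
S_n\leq\sum_B\E S_{\abs B}+n^{\kappa-5\epsilon}\quad\text{w.o.p.}
\end{equation}
By \ref{F:super}, the sum is at most $\rho n+K$. So $S_n\leq\rho n+n^{\kappa-4\epsilon}$ w.o.p.

\smallskip\emph{Step 2: the mean.}
Given a large integer $b$, let $K=\floor{b^{\zeta/(1-\zeta)}}$ and $n=Kb$, so that $K\sim n^\zeta$. Then \eqref{eq:upper} applies with all blocks of length $b$. Since also $S_n\geq\rho n-n^\theta$ w.o.p., we must have
\[
\rho b-\E S_b\leq 2n^\theta/K\leq Cb^{(\theta-\zeta)/(1-\zeta)}.
\]
This exponent is less than $\kappa$, because $\kappa\leq\frac12$ implies $\epsilon<\zeta(1-\kappa)$. Together with $v_b\leq b^a$, this gives some $a'\in(0,\kappa)$ such that $\E(\rho b-S_b)_+\leq b^{a'}$ for all large $b$.

\smallskip\emph{Step 3: the lower tail.}
Let $\zeta'=(\kappa-a')/2$, $\epsilon'=\zeta'\kappa/4$, and $K=\floor{n^{\zeta'}}$. Write $n+1=\sum_{s=1}^K(b_s+1)$, with the $b_s$ differing by at most one. By \ref{F:super}, $S_n$ stochastically dominates $\rho n-K-\sum_s\xi_s$, where the $\xi_s$ are independent and distributed as $(\rho b_s-S_{b_s})_+$. W.o.p.\ all the $\xi_s$ are at most $y=(2n^{1-\zeta'})^{\kappa+\epsilon'}$. Applying \eqref{eq:chernoff} to the variables $\min(\xi_s,y)$, we find that w.o.p.
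\[
\rho n-S_n\leq K+2Kn^{a'}+n^{\epsilon'}y\leq3n^{\kappa-\zeta'}+Cn^{\kappa-2\epsilon'}.
\]
With Step~1, this is the desired contradiction.
\end{proof}

\subsection{Large avalanches are rare}

\begin{prop}\label{prop:rare}
$\beta\geq\kappa$.
\end{prop}

\begin{proof}
We may assume $\kappa>0$. Fix $\delta\in(0,\frac1{10})$, and let $\epsilon=\delta\kappa/10$ and $\theta=\kappa+\epsilon$. The function $\phi_b(x)=\E(x-S_b)_+$ is convex, nondecreasing, and $1$-Lipschitz. By \ref{F:super}, $\phi_b(\rho b)\geq\phi_b(\E S_b)-1=v_b/2-1$. So Proposition~\ref{prop:fluct} provides infinitely many $b$ with
\[
\phi_b(\rho b)\geq b^{\kappa-\epsilon}.
\]
We let $b\to\infty$ through these values. Put $K=\ceil{b^\delta}$, $n=5Kb$, and $\ell=\ceil{b^{1-\delta}}$, and define $w$ and $H$ as in Lemma~\ref{lem:round}. Let $A=Kb^{\kappa-\epsilon}$. Since $\theta\leq\frac23$ and $\epsilon\leq\delta/20$,
\begin{equation}\label{eq:small}
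\frac{n^\theta}A\leq CK^{\theta-1}b^{2\epsilon}\to0,\qquad\frac{Kw}A\leq Cb^{2\epsilon-\delta\kappa}\to0 .
\end{equation}

Add a particle to $\sigma$ at $\ceil{n/2}$ and stabilize, obtaining $\sigma'\sim\pi_n$. The visited sites form an interval containing $\ceil{n/2}$. If there are at least $n/2$ of them, they include the $Kb$ sites immediately to the left of $\ceil{n/2}$ or the $Kb$ sites immediately to its right. Let $I$ be either of these two intervals, divided into $K$ blocks of length $b$. Let $F$ be the event that all of $I$ is visited and that all inputs of these blocks are at most $H$. We claim that $F$ fails w.o.p.

For each block $B$, let $\xi_B=\abs{\sigma(B)}-N^\eta_B(0,0)\geq0$ be the number of particles it loses when it is woken and stabilized in isolation. Suppose that $F$ occurs, that the conclusion of Lemma~\ref{lem:round} holds, and that \eqref{eq:regular} holds for $\sigma$ and $\sigma'$. Then \eqref{eq:woken} gives $\abs{\sigma'(B)}\leq N_B^\eta(0,0)+80w$ for every block, and so
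\begin{equation}\label{eq:loss}
\sum_B\xi_B\leq\abs{\sigma(I)}-\abs{\sigma'(I)}+80Kw\leq2n^\theta+80Kw=o(A).
\end{equation}

On the other hand, condition on any $\sigma$ satisfying \eqref{eq:regular}. The $\xi_B$ are then independent, and by \ref{F:dom} each one stochastically dominates $(\abs{\sigma(B)}-S_b)_+$, with $S_b$ independent of $\sigma$. This last variable is always at most $b$, and w.o.p.\ it is at most $y=2b^\theta$. Hence $\E[\min(\xi_B,y)\mid\sigma]\geq\phi_b(\abs{\sigma(B)})-1$ for large $b$. By the properties of $\phi_b$ and \eqref{eq:small},
\[
\sum_B\E[\min(\xi_B,y)\mid\sigma]\geq K\phi_b\Bigl(\frac{\abs{\sigma(I)}}K\Bigr)-K\geq K\phi_b(\rho b)-n^\theta-K\geq\frac A2
\]
for large $b$. Since $A/y\geq\frac12b^{\delta-2\epsilon}$, the bound \eqref{eq:chernoff} shows that $\sum_B\xi_B\geq A/4$ w.o.p. This is incompatible with \eqref{eq:loss}, which proves the claim.

By \cite[Proposition~5.8]{JJM}, the expected number of jumps along a directed edge in a stationary avalanche equals that of a single simple random walk started at the same site and killed on leaving $\In$. This is at most $n$. By Markov's inequality, the probability that one of the $2K$ inputs exceeds $H$ is at most $2Kn/H$. Accounting for both choices of $I$,
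\[
q_n\leq\frac{4Kn}H+Ce^{-n^c}\leq Cb^{1+2\delta-(1-\delta)(1+\kappa)}\leq Cb^{4\delta-\kappa}.
\]
Since $n\sim5b^{1+\delta}$, we obtain $\beta\geq(\kappa-4\delta)/(1+\delta)$. Let $\delta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
By definition $\alpha\leq\kappa$. Since Theorem~\ref{thm:remix} holds for all $\theta\in(\kappa,1)$, we also have $\gamma\leq\kappa$.

A central avalanche that ejects a particle from $\In$ visits at least $n/2$ sites. So Lemma~\ref{lem:atom} with $J=\In$ gives
\begin{equation}\label{eq:atom}
\max_k\P(S_n=k)\leq q_n .
\end{equation}
If $\P(\abs{S_n-\rho n}\leq n^a)\to1$, then $(2n^a+1)q_n\geq\frac12$ for large $n$. Thus $\beta\leq\alpha$.

Next, $d_n(t)$ is the total variation distance between $\pi_n\otimes\pi_n$ and the law of $(\sigma_0,\sigma_t)$ in the stationary chain. Since $\abs{\sigma_t}\leq\abs{\sigma_0}+t$ always, independent copies $S_n$ and $S_n'$ satisfy $\P(S_n'>S_n+t_n)\leq\frac14$. By symmetry and \eqref{eq:atom},
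\[
\tfrac12\leq\P(\abs{S_n-S'_n}\leq t_n)\leq(2t_n+1)q_n .
\]
Thus $\beta\leq\gamma$. Propositions~\ref{prop:rare} and~\ref{prop:half} now give $\alpha=\beta=\gamma=\kappa\leq\frac12$. In particular, Theorems~\ref{thm:reg}--\ref{thm:remix} have been proven for all $\theta\in(\alpha,1)$.

Finally, $v_n^2\leq\Var S_n\leq\E(S_n-\rho n)^2\leq Cn^{2\theta}$ for every $\theta>\kappa$. With Proposition~\ref{prop:fluct}, this shows that the upper limit of $\log(1+\Var S_n)/(2\log n)$ is $\kappa$.
\end{proof}

\end{document}
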